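\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sI}{{\mathcal I}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Rank two bundles on $\PP^5$ and on\\ rational homology projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Chern classes of indecomposable rank two bundles with even determinant on $\PP^5$ in characteristic two: the only restriction is Schwarzenberger's congruence. We also show that in every dimension the statement of Hartshorne's splitting conjecture becomes false if complex projective space is replaced by a Fano variety with the same rational cohomology and canonical complete intersection singularities.
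\end{abstract}

\section*{Introduction}

Horrocks' criterion \cite{Ho64}, like its version for Segre--Veronese varieties \cite{Sc}, detects direct sums of line bundles by the vanishing of cohomology. For bundles of small rank one expects that much weaker hypotheses suffice. Hartshorne \cite{Ha} conjectured that every rank two bundle on $\PP^n$ splits if $n\ge 7$. The problem of Grauert and Schneider \cite{GS} asks whether this holds at least for the bundles that are not stable, as soon as $n\ge4$. Both questions are open over $\CC$.

They are closely tied to the problem of deciding which Chern classes occur. On $\PP^2$ and $\PP^3$ all classes allowed by the Riemann--Roch formula do \cite{Sw,Ho68,AR}. On $\PP^5$ the basic example of an indecomposable rank two bundle is Tango's stable bundle in characteristic two \cite{Ta}, which has $c_1=0$ and $c_2=3$ after a twist. Our main result solves the problem on $\PP^5$ in this characteristic for even $c_1$. After twisting we may assume that $c_1=0$. Stability always means slope stability.

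\begin{theorem}\label{main}
Let $K$ be an algebraically closed field of characteristic two and let $c\in\ZZ$. There is an indecomposable rank two vector bundle $\sE$ on $\PP^5_K$ with $c_1(\sE)=0$ and $c_2(\sE)=c$ if and only if
$$c(c+1)\equiv 0 \pmod{12}.$$
Suppose that this congruence holds.
\begin{enumerate}
\item[(a)] For each of the infinitely many $k\ge1$ such that $c+k^2$ is a positive multiple of $12$, one can choose $\sE$ with $H^0(\sE(-k))\ne0$ and $H^0(\sE(-k-1))=0$.
\item[(b)] If $c>0$, one can choose $\sE$ semistable. If moreover $24\nmid c$, one can choose $\sE$ stable.
\end{enumerate}
\end{theorem}

In particular: {\it for a rank two bundle with even determinant on $\PP^5$ in characteristic two, neither the Chern classes nor a high order of instability can force a splitting.} All bundles in the theorem are syzygy sheaves of three explicit forms.

\begin{example}
Let
$$f=x_0x_5^{27}+x_1^3x_4^{25},\quad s=x_2^{12}x_1^6+x_3^{16}x_0^2,\quad t=x_2^{12}x_5^{54}+x_3^{16}x_4^{50}.$$
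In characteristic two the kernel $\sE$ of
$$(s^2,\ t^2,\ f^3+st)\colon\ \sO(90)\oplus\sO(-6)\oplus\sO(42)\longrightarrow\sO(126)$$
is an indecomposable vector bundle on $\PP^5$ with $c_1=c_2=0$. It has $\sO(6)$ as a subsheaf. This is the case $(d_1,d_2,e)=(1,3,-6)$ of Proposition \ref{bundle}.
\end{example}

The second result concerns large dimensions and characteristic zero. It shows that the properties of $\PP^n$ listed below cannot by themselves give a proof of Hartshorne's conjecture.

\begin{theorem}\label{singular}
For every $n\ge2$ there is a normal complex Fano variety $X$ of dimension $n$ with the following properties.
\begin{enumerate}
\item[(a)] $X$ is a local complete intersection with canonical singularities.
\item[(b)] $X$ is a rational homology manifold, $H^*(X,\QQ)\cong\QQ[h]/(h^{n+1})$, and $\Pic X\cong\ZZ$.
\item[(c)] No line bundle on $X$ has intermediate cohomology.
\item[(d)] The trivial bundle $\sO_X^2$ specializes to an indecomposable vector bundle.
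\end{enumerate}
\end{theorem}

We do not settle Hartshorne's conjecture, and Theorem \ref{main} leaves the case of odd $c_1$ open.

Several ideas come from earlier work. Varying a bundle by changing the grading of its module of sections is due to Horrocks \cite{Ho78}; see also \cite{AO,Ca}. The module that we use was modelled on Tango's bundle, whose geometry is described in \cite{DMS,Fa}. Our bundles have a section vanishing on a multiple structure on a linear space. The canonical class of this structure can be varied independently of its degree, as in Ferrand's doubling of space curves \cite{Fe}. On $\PP^4$, Mohan Kumar \cite{Ku} constructed indecomposable rank two bundles in every positive characteristic, and Mohan Kumar, Peterson and Rao \cite{KPR} found non-split specializations of split bundles in characteristic two. The proof of Theorem \ref{main} does not depend on any of these constructions.

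The varieties in Theorem \ref{singular} are the punctual Quot schemes studied in \cite{BJS,It}, and their geometric properties are known. Our contribution is the observation that they carry the bundles in (d). For splitting results on smooth Fano varieties with $b_2=b_4=1$ see \cite{MOS}.

\section{Preliminaries and Notation}

Let $A$ be a commutative ring of characteristic two. For a vector or matrix $u$ over $A$, we write $u^{(2)}$ for the result of squaring all entries. To three vectors $v,a,b\in A^2$ we attach the elements
\begin{equation}\label{forms}
\begin{aligned}
f&=\det(v,b)=v_1b_2+v_2b_1,\\
s&=\det(a,v^{(2)})=a_1v_2^2+a_2v_1^2,\\
t&=\det(a,b^{(2)})=a_1b_2^2+a_2b_1^2,\\
g&=f^3+st.
\end{aligned}
\end{equation}
They do not change under the substitution
\begin{equation}\label{action}
(v,a,b)\longmapsto(\gamma v,\ \gamma^{(2)}a,\ \gamma b),\qquad \gamma\in\SL_2(A),
\end{equation}
because $(\gamma u)^{(2)}=\gamma^{(2)}u^{(2)}$. Interchanging $v$ and $b$ fixes $f$ and $g$ and interchanges $s$ and $t$.

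We consider the ideal $J=(s^2,t^2,g)$, the syzygy module
$$M=\ker\big((s^2,t^2,g)\colon A^3\to A\big),$$
and the Koszul syzygy $\sigma=(g,0,s^2)\in M$. A vector over a local ring is {\it unimodular} if one of its entries is a unit.

\begin{lemma}\label{local}
Let $A$ be a regular local ring of characteristic two. Suppose that $s$ and $t$ have no common factor and that at least one of $v,a,b$ is unimodular. Then $M$ is free of rank two. Moreover:
\begin{enumerate}
\item[(i)] Let $b$ be unimodular. Apply (\ref{action}) to get $b=(1,0)$, and write $v=(x,y)$ and $a=(\alpha,t)$. Then the coordinates of $\sigma$ in a suitable basis of $M$ are
$$g=y^3+\alpha ty^2+t^2x^2\quad\hbox{and}\quad \psi=x^4+\alpha^2x^2y+\alpha^3tx^2+\alpha^4y^2.$$
\item[(ii)] If $v$ is unimodular, then $\sigma$ is part of a basis of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By assumption $J$ is the unit ideal or has grade at least two.

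Suppose that $b=(1,0)$. Then $f=y$, $t=a_2$ and $s=\alpha y^2+tx^2$, which gives the formula for $g$. We compute
$$s^2=\alpha^2y^4+t^2x^4,\qquad
(\alpha^2y+\alpha^3t)\,g=\alpha^2y^4+t^2(\alpha^2x^2y+\alpha^3tx^2+\alpha^4y^2).$$
Adding the two equations yields
\begin{equation}\label{relation}
s^2+t^2\psi+(\alpha^2y+\alpha^3t)\,g=0.
\end{equation}
Thus $J=(t^2,g)$, and the syzygies of the pair $t^2,g$ are generated by the Koszul relation. Hence
$$\rho=(1,\ \psi,\ \alpha^2y+\alpha^3t)\quad\hbox{and}\quad\kappa=(0,\ g,\ t^2)$$
form a basis of $M$. By (\ref{relation}) we have $\sigma=g\rho+\psi\kappa$. This proves (i). Interchanging $v$ and $b$ turns the basis element $\kappa$ into $\sigma$, which proves (ii).

It remains to prove that $M$ is free when $a$ is unimodular. We may check this over the finite free local extension
$$A'=A[z_1,z_2]/(z_1^2-a_1,\ z_2^2-a_2).$$
The vector $z=(z_1,z_2)$ is unimodular. Choose $\gamma\in\SL_2(A')$ with $\gamma z=(1,0)$. After applying (\ref{action}) we have $a=(1,0)$, so that $s=v_2^2$ and $t=b_2^2$. Put
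$$p=s+v_1^2f,\qquad q=t+b_1^2f.$$
Since $f^2=b_1^2s+v_1^2t$, we obtain
$$b_1^2p+v_1^2q=f^2,\qquad pq=st+f^3+v_1^2b_1^2f^2.$$
Therefore the $2\times2$ minors of the matrix
$$\begin{pmatrix}
p+b_1^2v_1^4 & b_1^6 & q\\
v_1^6 & q+b_1^4v_1^2 & p
\end{pmatrix}$$
are
$$p^2+v_1^4f^2=s^2,\qquad q^2+b_1^4f^2=t^2,\qquad pq+v_1^2b_1^2f^2=g.$$
The ideal $JA'$ is again the unit ideal or has grade at least two. By the Hilbert--Burch theorem, $M\otimes_AA'$ is free of rank two.
\end{proof}

\section{Proof of the main result}

In this section $K$ has characteristic two, and $x_0,\ldots,x_5$ are coordinates on $\PP^5$. Let $d_1,d_2\ge1$ and $e$ be integers with
$$e\le 3\min(d_1,d_2).$$
Put $\delta=d_1+d_2$ and $m=\delta-e$. The numbers $2d_i+m=2d_i+\delta-e$ and $d_i+\delta+2m=d_i+3\delta-2e$ are positive. We substitute
\begin{align*}
v&=(x_0^{d_1},\ x_1^{d_2}),\\
a&=(x_2^{2d_1+m},\ x_3^{2d_2+m}),\\
b&=(x_4^{d_1+\delta+2m},\ x_5^{d_2+\delta+2m})
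\end{align*}
in (\ref{forms}). The resulting polynomials are homogeneous, of degrees
$$\deg f=2\delta+2m,\quad\deg s=2\delta+m,\quad\deg t=4\delta+5m,\quad\deg g=6\delta+6m.$$
Let $\sF$ be the kernel of
$$(s^2,t^2,g)\colon\ \sO(-4\delta-2m)\oplus\sO(-8\delta-10m)\oplus\sO(-6\delta-6m)\longrightarrow\sO,$$
and define
$$\sE=\sE_{d_1,d_2,e}=\sF(9\delta+9m).$$

\begin{proposition}\label{bundle}
The sheaf $\sE$ is a rank two vector bundle on $\PP^5$ with
$$c_1(\sE)=0,\qquad c_2(\sE)=12d_1d_2-e^2.$$
The bundle $\sE(e)$ has a section whose zero set is the linear space $\Lambda=\{x_0=x_1=0\}$.
\end{proposition}

\begin{proof}
The form $s$ involves only $x_0,\ldots,x_3$, and $t$ involves only $x_2,\ldots,x_5$. A common factor would therefore be a polynomial in $x_2,x_3$. It would divide the coefficients $a_1$ and $a_2$ of $s$, so it is constant.

Now fix a point of $\PP^5$, and dehomogenize with respect to a coordinate that does not vanish there. One of $v,a,b$ is unimodular in the local ring of the point. By Lemma \ref{local}, $\sF$ is locally free of rank two. Since the three forms have no common factor, $c_1(\sF)=-18\delta-18m$, and so $c_1(\sE)=0$.

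The syzygy $\sigma=(g,0,s^2)$ is a section of $\sF(10\delta+8m)=\sE(e)$. By Lemma \ref{local}(ii), its zero scheme $Z$ is supported in $\Lambda$. We compute the length of $Z$ in the two-dimensional regular local ring $A$ at the generic point of $\Lambda$. In this ring $b$ is unimodular and $t$ is a unit. By Lemma \ref{local}(i) and (\ref{relation}), the ideal of $Z$ is $(g,\psi)=(g,s^2)$.

Write $\ell(u,w)$ for the length of $A/(u,w)$. For coprime elements it is additive with respect to products in either argument. In the notation of the lemma we have $(f,s)=(y,x^2)$ and $(x,y)=(v_1,v_2)$. Hence
$$\ell(g,s^2)=2\,\ell(g,s)=2\,\ell(f^3,s)=6\,\ell(y,x^2)=12\,\ell(v_1,v_2)=12d_1d_2.$$
So $Z$ has support $\Lambda$ and degree $12d_1d_2$. This degree equals $c_2(\sE(e))=c_2(\sE)+e^2$.
\end{proof}

\begin{proposition}\label{stability}
The bundle $\sE=\sE_{d_1,d_2,e}$ is indecomposable. If $e\le0$, then $H^0(\sE(e))\ne0$ and $H^0(\sE(e-1))=0$. If $e>0$, then $\sE$ is stable.
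\end{proposition}

\begin{proof}
The section $\sigma$ gives an exact sequence
$$0\to\sO(-e)\to\sE\to\sI_Z(e)\to0.$$
For $e\le0$ the assertions about $H^0$ follow at once. If $\sE$ were $\sO(j)\oplus\sO(-j)$, then $\sigma$ would be a pair of forms of degrees $e+j$ and $e-j$. Their common zero set is nonempty of codimension two, so both degrees would be positive. This is impossible for $e\le0$.

Let $e>0$. A stable bundle is indecomposable, and stability amounts to $H^0(\sE)=0$. We prove this vanishing by restricting to $P=\{x_2=x_3=0\}\cong\PP^3$.

The zero scheme $C$ of $\sigma|_P$ is supported on the line $P\cap\Lambda$. Along this line $b$ is unimodular, and $a$ vanishes identically on $P$. By Lemma \ref{local}(i), the ideal of $C$ is locally $(y^3,x^4)$. In particular
\begin{equation}\label{cube}
\sI_C\subset(v_1,v_2)^3\,\sO_P.
\end{equation}
On the plane $x_5=0$ in $P$ we have $b=(b_1,0)$, and we can take $\gamma$ diagonal in (\ref{action}). So $C$ meets this plane in the scheme with ideal $(v_1^4,v_2^3)$. In the same way, $C$ meets the plane $x_4=0$ in the scheme with ideal $(v_1^3,v_2^4)$.

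Let $F$ be a form of degree $e$ on $P$ that vanishes on $C$. The ideal $(v_1,v_2)^3$ is saturated, because it is a power of a complete intersection of codimension two. Its generators have degree at least $3\min(d_1,d_2)\ge e$. By (\ref{cube}), $F$ is therefore a $K$-linear combination of the monomials $v_1^iv_2^{3-i}$. It lies in both of the monomial ideals $(v_1^4,v_2^3)$ and $(v_1^3,v_2^4)$ of $K[x_0,x_1]$. None of the four monomials lies in both, so $F=0$.

The sequence
$$0\to\sO_P(-e)\to\sE|_P\to\sI_C(e)\to0$$
now shows that $H^0(\sE|_P(j))=0$ for all $j\le0$. Vanishing for all $j\le0$ passes from a hyperplane to the ambient space, since a section would be divisible by every power of the equation of the hyperplane. Applying this twice gives $H^0(\sE)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sE$ be a rank two bundle with $c_1=0$ and $c_2=c$. The Riemann--Roch formula on a hyperplane gives
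$$\chi(\sE|_{\PP^4})=2+\frac{c^2-35c}{12}.$$
So $c(c+1)\equiv0\pmod{12}$ is necessary. This congruence says that $c$ is congruent to $0$, $3$, $8$ or $11$ modulo $12$. Equivalently, $-c$ is a square modulo $12$.

Conversely, assume that it holds. Then there are infinitely many $k\ge1$ with $c+k^2=12d$ for some $d\ge1$. For each of them, Propositions \ref{bundle} and \ref{stability} show that $\sE_{1,d,-k}$ is an indecomposable bundle with $c_1=0$ and $c_2=c$ that satisfies (a).

For (b) let $c>0$. We choose the parameters from the following table.
$$
\begin{array}{c|c}
c & (d_1,d_2,e)\\ \hline
12d-1,\quad d\ge1 & (1,d,1)\\
12d-4,\quad d\ge1 & (1,d,2)\\
12d-9,\quad d\ge1 & (1,d,3)\\
24d-36,\quad d\ge2 & (2,d,6)\\
12d,\quad d\ge1 & (1,d,0)
\end{array}
$$
In every row $e\le3\min(d_1,d_2)$. The first four rows cover all admissible $c>0$ with $24\nmid c$, and the bundles are stable by Proposition \ref{stability}. The last row covers the remaining values. There $H^0(\sE(-1))=0$, so the bundle is semistable.
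\end{proof}

\section{Proof of the result on singular varieties}

From now on the ground field is $\CC$, and $\tau$ is a coordinate on $\Af^1$. Let $Q_n$ be the Quot scheme of submodules $L\subset\CC[\tau]^2$ of colength $n$. It is smooth of dimension $2n$. The characteristic polynomial of $\tau$ acting on $\CC[\tau]^2/L$ defines a morphism $Q_n\to\Af^n$. Let $X=X_n$ be the scheme-theoretic fibre over the polynomial $\tau^n$.

We use two known facts.
\begin{enumerate}
\item[(1)] The punctual Quot scheme $X$ is a normal projective variety of dimension $n$ with Gorenstein canonical singularities, and it is Fano \cite{BJS,It}.
\item[(2)] $X$ is the Schubert variety of the coweight $(n,0)$ in the affine Grassmannian of $\mathrm{GL}_2$. By Lusztig's theorem \cite{Lu}, the total dimension of its local intersection cohomology along the orbit of a coweight $\mu$ is the multiplicity of the weight $\mu$ in $\mathrm{Sym}^n\CC^2$.
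\end{enumerate}

\begin{proposition}\label{geometry}
The variety $X$ has properties (a), (b) and (c) of Theorem \ref{singular}.
\end{proposition}

\begin{proof}
$X$ has dimension $n$ and is cut out by $n$ equations in the smooth variety $Q_n$. Together with (1) this gives (a).

All weight multiplicities of $\mathrm{Sym}^n\CC^2$ equal one. By (2) the intersection complex of $X$ is the shifted constant sheaf, so $X$ is a rational homology manifold.

Let $e_1,e_2$ be the standard basis of $\CC[\tau]^2$. By the Hermite normal form, every $L\in X$ has a unique basis
$$\tau^ke_1,\quad \tau^{n-k}e_2+u(\tau)e_1\qquad\hbox{with } 0\le k\le n \hbox{ and }\deg u<k.$$
The modules with a given $k$ form an affine space of dimension $k$. The union of the cells with $k\le j$ is the closed subset defined by $\tau^je_1\in L$. Hence $X$ has the same integral cohomology groups as $\PP^n$. The powers $h,\ldots,h^n$ of an ample class are nonzero, so $H^*(X,\QQ)=\QQ[h]/(h^{n+1})$.

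Since $b_2(X)=1$, every line bundle is nef or has an ample inverse. As $X$ is Fano with Gorenstein canonical singularities, the Kawamata--Viehweg vanishing theorem and Serre duality give (c). They also give $H^1(\sO_X)=H^2(\sO_X)=0$. Therefore $\Pic X\cong H^2(X,\ZZ)\cong\ZZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{singular}]
It remains to prove (d). Consider the universal sequence
$$0\to\sL\to\sO^2_{X\times\Af^1}\to\sM\to0.$$
The sheaf $\sM$ is flat over $X$. So $\sL$ is flat over $X$ as well, and its restriction to $\{L\}\times\Af^1$ is the free module $L$. Thus $\sL$ is a vector bundle of rank two. By the Cayley--Hamilton theorem $\tau^n$ annihilates $\sM$. Hence $\sL$ is trivial on $X\times\{\lambda\}$ for every $\lambda\ne0$. It follows that
$$\sE=\sL|_{X\times\{0\}}$$
is a specialization of $\sO_X^2$, and that $c_1(\sE)=c_2(\sE)=0$.

We restrict $\sE$ to a rational curve. Fix a submodule $N\subset\CC[\tau]^2$ belonging to $X_{n-1}$. The modules $L$ with $\tau N\subsetneq L\subsetneq N$ correspond to the lines in $N/\tau N\cong\CC^2$, and they form a curve $\PP^1\subset X$. The sequences
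$$0\to\tau N/\tau L\to L/\tau L\to L/\tau N\to0$$
fit together to an exact sequence
$$0\to\sO_{\PP^1}(1)\to\sE|_{\PP^1}\to\sO_{\PP^1}(-1)\to0.$$
Indeed, $L/\tau N$ is the tautological line, and $\tau N/\tau L\cong N/L$ is the tautological quotient. So $\sE|_{\PP^1}$ is not trivial.

Suppose that $\sE$ were a direct sum of two line bundles. Their rational first Chern classes would be $rh$ and $-rh$ for some $r\in\QQ$, and $r^2h^2=-c_2(\sE)=0$. Since $n\ge2$ we have $h^2\ne0$, so $r=0$. Then both summands would be trivial on the curve $\PP^1$, a contradiction.
\end{proof}

\end{document}
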